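# A Classical Wishart Model for Copies of a Mixed Quantum State

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quantum statistical inference starts from independent copies of an unknown $d\times d$ density matrix $\rho$. When $d$ is fixed, local asymptotic normality replaces these copies by a Gaussian model. When $d$ grows, much less is known about how the copies compare with classical data. We show that, for well-conditioned $\rho$ and every $k\ge d$, a sample of $kd$ copies and a Wishart matrix with $k$ degrees of freedom and scale $\rho$ can be converted into each other. The error is $e^{-k}$, and the sample size changes only by a factor independent of the dimension. We then determine how many copies must be measured so that $m$ copies can be rebuilt from the classical outcome. For states of condition number at most $\kappa$, where $\kappa\ge2$, the answer is $\min\{md^2,\ \kappa(m+d^2)\}$ up to absolute constants. For bounded $\kappa$ this improves the $md^2$ copies used by optimal tomography to $m+d^2$.

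## 1 Introduction

A quantum sample of size $n$ is the state $\rho^{\otimes n}$, where $\rho$ is an unknown positive semi-definite matrix of order $d$ and trace one. A basic question is how much of this sample survives a measurement. If $m$ copies can be rebuilt from the outcome, then the outcome is as useful as $m$ copies for every purpose, including purposes chosen later. (A procedure that measures its input and builds its output from the outcome alone is called measure-and-prepare, or entanglement breaking.)

Some loss is unavoidable. Non-commuting states cannot be broadcast (Barnum et al., 1996), and $n$ copies cannot be recovered in full from a classical memory, even asymptotically (Yang et al., 2018). The obvious method is to estimate $\rho$ and prepare $m$ copies of the estimate. With optimal tomography this takes of order $md^2$ copies (Pelecanos et al., 2025a,b), so the yield per copy vanishes as the dimension grows.

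More is known in fixed dimension. Kahn and Guţă (2009) approximate a quantum sample locally by a Gaussian model. For qubits, Guţă et al. (2010) and Bowles et al. (2011) use such approximations to study classical transmission, purification and dilution. Kazi and Marvian (2026) find optimal linear conversion rates for qubits and treat measure-and-prepare conversion as well.

In growing dimension, the known results point the other way. Fanizza et al. (2026) and Jeon et al. (2026) show that making $m$ additional copies of a worst-case state takes of order $md^2$ copies. Fanizza et al. prove the same for making $m$ copies of its transpose, which implies that tomography is an optimal measure-and-prepare method when $\rho$ is unrestricted. Li et al. (2026) give other tasks for which passing through classical data has a dimension-dependent cost.

To our knowledge, it has remained open whether a constant fraction of a high-dimensional, well-conditioned quantum sample can pass through classical data. We show that it can, as soon as there are of order $d^2$ copies, and that the classical data may be taken to be a sample covariance matrix. We also find the optimal number of copies, up to absolute constants, for every dimension, output size and condition number $\kappa\ge2$.

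### 1.1 A comment on the constant factor

Asymptotic equivalence usually compares two experiments of the same size through a normal approximation. Such approximations are expensive in high dimension. Even a Wishart matrix needs $k\gg d^3$ degrees of freedom to be close to a Gaussian matrix in total variation (Bubeck et al., 2016).

Giving up a constant fraction of the sample allows a different argument. A Wishart matrix can be split into two independent Wishart summands by a matrix beta variable, without knowledge of its scale (Muirhead, 1982, Thm. 3.3.1; Uhlig, 1994). Dharamshi et al. (2025) develop this kind of thinning for general sufficient statistics. We split a quantum sample in a similar way, keeping one part in a convenient form and discarding the other.

## 2 A Wishart Model for Quantum Samples

Let $\delta(\sigma,\sigma')=\frac12\|\sigma-\sigma'\|_1$ be the trace distance, which for probability distributions is total variation. "Within $\varepsilon$" always refers to $\delta$. Measurements, preparations and Markov kernels all count as channels, and channels do not increase $\delta$. No channel below depends on the unknown matrix.

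The Wishart distribution $W_d(k,\Sigma)$ is the law of $ZZ^*$, where the $k$ columns of $Z$ are independent, centered, circularly symmetric complex normal vectors with covariance $\Sigma$. By sufficiency, observing $ZZ^*$ is equivalent to observing $Z$.

**Theorem 1 (Comparison).** *Fix $0<a\le b$. There is an integer $C=C(a,b)$ with the following property. For all $k\ge d\ge1$ there are a measurement $\mathcal M$ and a preparation $\mathcal R$ such that*
$$
\delta\big(\mathcal M(\rho^{\otimes Ckd}),\,W_d(k,\rho)\big)\le e^{-k},
\qquad
\delta\big(\mathcal R(W_d(Ck,\rho)),\,\rho^{\otimes kd}\big)\le e^{-k}
$$
*for every density matrix with $aI\le d\rho\le bI$.*

The comparison is global. It needs no reference state, no shrinking neighborhood and no gaps between eigenvalues.

**Corollary 2 (Risks and Blocks).** *Let $k\ge d$, and let $\rho$ range over any set of states with $aI\le d\rho\le bI$.*

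*(a) For a loss with values in $[0,1]$, let $R_Q(n)$ be the minimax risk from $n$ copies and $R_W(k)$ the minimax risk from $W_d(k,\rho)$. Then*
$$
R_Q(Ckd)\le R_W(k)+e^{-k},\qquad R_W(Ck)\le R_Q(kd)+e^{-k}.
$$

*(b) Let $0<\varepsilon<1$ and $j=d+\lceil\log(Ck/\varepsilon)\rceil$. Every procedure on $kd$ copies can be simulated to within $\varepsilon+e^{-k}$ from the outcomes of one fixed measurement, applied separately to $\lceil Ck/j\rceil$ blocks of $Cjd$ copies.*

Chen et al. (2024) found that, for tomography, the benefit of joint measurement saturates at blocks of about $d^2$ copies. Part (b) shows that blocks of order $d^2+d\log(k/\varepsilon)$ suffice for all tasks on well-conditioned states.

The proof of Theorem 1 moves among four models indexed by a positive-definite matrix $X$, whose trace need not be one:
$$
\begin{aligned}
\mathsf P_t(X)&=e^{-t\operatorname{tr}X}\bigoplus_{N\ge0}\frac{(tX)^{\otimes N}}{N!}&&\text{(Poisson)},\\
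\mathsf F_k(X)&=\Big[\det(I+X)^{-1}\bigoplus_{j=0}^d\wedge^jX\Big]^{\otimes k}&&\text{(fermionic)},\\
\mathsf B_k(X)&=\Big[\det(I-X)\bigoplus_{j\ge0}\operatorname{Sym}^jX\Big]^{\otimes k}&&\text{(bosonic, for }X<I),
\end{aligned}
$$
and $\mathsf G_k(X)$, the law of $k$ independent complex normal vectors with precision matrix $X$.

Let $X$ range over $aI\le X\le bI$ and let $X'$ be a function of $X$. For two of these models, write $\mathsf E(X)\succeq\mathsf E'(X')$ if the following holds for some integer $C$ independent of $d$ and $k$: for every $k\ge d$, one channel takes $\mathsf E_{Ck}(X)$ to within $Ce^{-k}$ of $\mathsf E'_k(X')$ for all $X$. This relation is transitive. We write $X^{-T}$ for the inverse transpose.

**Proposition 3 (Conversions).** *Fix $s>0$ and $y>b$.*

1. *$\mathsf P(X)\succeq\mathsf P(sX)$, $\ \mathsf G(X)\succeq\mathsf G(sX)$, $\ \mathsf G(X)\succeq\mathsf G(X^T)$ and $\mathsf F(X)\succeq\mathsf F(X^{-T})$.*
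2. *$\mathsf G(X)\succeq\mathsf B((I+X)^{-1})$. If $b<1$, then $\mathsf B(X)\succeq\mathsf G(I-X)$.*
3. *If $b<1$, then $\mathsf B(X)\succeq\mathsf P(X)$. If $b\le1/16$, then $\mathsf P(X)\succeq\mathsf F(X)$.*
4. *$\mathsf F(X)\succeq\mathsf B(X/y)$.*

The first two parts are exact and standard. Part 2 passes between quantum and classical data, but it changes the parameter by a fractional linear map. Parts 3 and 4 are the new steps, and they make it possible to undo that change. All proofs are in Section 5.

## 3 Example: Sending Mixed States over a Classical Line

Suppose a sender holds $n$ copies of $\rho$ and can transmit only classical data, and the receiver wants $m$ copies. Both know that the ratio of the largest to the smallest eigenvalue of $\rho$ is at most $\kappa$. Let $N(d,m,\kappa)$ be the least $n$ for which some measure-and-prepare channel takes $\rho^{\otimes n}$ to within $1/20$ of $\rho^{\otimes m}$ for every such $\rho$. The error is measured on the joint state of all $m$ outputs.

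**Theorem 4 (Transmission).** *There are absolute constants $c,C>0$ such that, for all $d\ge2$, $m\ge1$ and $\kappa\ge2$,*
$$
c\,\min\{md^2,\ \kappa(m+d^2)\}\ \le\ N(d,m,\kappa)\ \le\ C\,\min\{md^2,\ \kappa(m+d^2)\}.
$$
*Any error $\varepsilon\in(0,1/2)$ can be achieved with $C\kappa\big(m+d^2+d\log(1/\varepsilon)\big)$ copies.*

For bounded $\kappa$, the first transmitted copy costs of order $d^2$ and each later copy costs a constant on average. In particular, the scale $k\ge d$ in Theorem 1 cannot be lowered by more than a constant factor, even if the Wishart model is replaced by another classical model. Tomography is optimal up to constants precisely when $\kappa$ is at least of order $\min\{m,d^2\}$.

The receiver can equally well prepare the transpose of each output state.

**Corollary 5 (Transposition).** *For fixed $\kappa\ge2$, the number of copies that an arbitrary channel needs to produce $(\rho^T)^{\otimes m}$ to within $1/20$ is of order $m+d^2$.*

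Thus the worst-case cost $md^2$ of Fanizza et al. (2026) is, for large $m$ and $d$, a feature of ill-conditioned states.

## 4 Discussion

Theorem 1 turns a question about all joint measurements into a question about a sample covariance matrix. Once there are of order $d^2$ copies, upper and lower bounds for classical covariance problems transfer to well-conditioned quantum states, with $d$ copies playing the part of one normal vector. The set of states in Corollary 2 is arbitrary, so structural assumptions such as sparsity transfer too.

The results have limits. We determine orders and not leading constants, and the long chain of conversions makes our constants large. The lower bound is proved at a fixed error. We also count only copies and make no claim about the number of gates needed to implement the channels.

## 5 Technical Details

For a partition $\lambda$ with at most $d$ rows, let $\pi_\lambda$ be the irreducible polynomial representation of $GL_d$ on $V_\lambda$. Its character is the Schur polynomial $s_\lambda$. We write $\lambda'$ for the conjugate partition, $|\lambda|$ for the number of boxes, and $1^k$ for a list of $k$ ones. The standard facts (A1)–(A6) are collected in Appendix A.

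**Definition 6 (partition function).** Let $f=\sum_\lambda f_\lambda s_\lambda$ be a Schur series. Inequalities between series are coefficientwise. Put
$$
\|f\|_X=\sum_\lambda|f_\lambda|\,s_\lambda(X).
$$
This norm is submultiplicative, because Littlewood–Richardson coefficients are nonnegative. If $f\ge0$ and $0<f(X)<\infty$, define the state
$$
\omega_f(X)=f(X)^{-1}\bigoplus_\lambda f_\lambda\,\pi_\lambda(X).
$$
A family of states *has partition function $f$* if, in a fixed basis, it equals $f(X)^{-1}\bigoplus_\lambda\pi_\lambda(X)\otimes D_\lambda$, where $D_\lambda\ge0$ does not depend on $X$ and $\operatorname{tr}D_\lambda=f_\lambda$.

Such a family is exactly interconvertible with $\omega_f$: measure $\lambda$, then discard or append the state $D_\lambda/f_\lambda$. Decomposing into irreducible representations shows that $\mathsf P_t$, $\mathsf F_k$ and $\mathsf B_k$ have partition functions $e^{t\operatorname{tr}X}$, $\det(I+X)^k$ and $\det(I-X)^{-k}$.

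**Lemma 7 (Splitting).** *Let $f,g,h\ge0$ be nonzero series. There is a channel that takes $\omega_f(X)$ to within $\varepsilon$ of $\omega_g(X)$ at every $X$ where the series converge and one of the following holds:*

*(a) $\|f-gh\|_X\le\varepsilon f(X)$;*

*(b) some series $f_0\ge0$ satisfies $f_0\le f$, $f_0\le gh$ and $f_0(X)\ge(1-\varepsilon)\max\{f(X),g(X)h(X)\}$.*

*Proof.* Decomposing each $V_\mu\otimes V_\nu$ shows that $\omega_g\otimes\omega_h$ has partition function $gh$. Hence a channel takes $\omega_{gh}$ exactly to $\omega_g\otimes\omega_h$, and we discard the second factor. It remains to show that $\delta(\omega_f,\omega_{gh})\le\varepsilon$.

In case (a), use $\|A/\operatorname{tr}A-B/\operatorname{tr}B\|_1\le2\|A-B\|_1/\operatorname{tr}A$ for positive operators. In case (b), both states dominate $(1-\varepsilon)\omega_{f_0}(X)$. ∎

We will also use two operations on the Poisson model.

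- *Filtering.* Let $\|A\|\le1$. Apply to each copy a two-outcome instrument whose successful outcome has Kraus operator $A$, and keep the successes. This takes $\mathsf P_t(X)$ exactly to $\mathsf P_t(AXA^*)$. In particular, $t$ can be decreased.
- *Poissonization.* If $\operatorname{tr}\rho=1$, then $\mathsf P_t(\rho)$ is a Poisson$(t)$ number of copies. By Chernoff's bound, $\lceil4t\rceil$ copies give $\mathsf P_t(\rho)$ to within $e^{-t}$, and $\mathsf P_{4t}(\rho)$ gives $\lfloor t\rfloor$ copies to within $e^{-t}$.

***Proof of Conversions, parts 1 and 2.*** The Poisson statement follows from $\mathsf P_t(sX)=\mathsf P_{st}(X)$. The Gaussian statements follow by rescaling or conjugating the vectors. The Hodge star identifies $\wedge^jX$ with $\det(X)\wedge^{d-j}(X^{-T})$, so a fixed unitary takes $\mathsf F_k(X)$ to $\mathsf F_k(X^{-T})$. Part 2 is (A5). ∎

***Proof of Conversions, part 3.*** Let $f$ and $g$ be the partition functions of the source and the target. In both cases the quotient is a Laplace transform,
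$$
f(X)/g(X)=\mathbb E\,e^{\operatorname{tr}XA},
$$
where $A$ is a shifted Wishart matrix or its negative:

| Conversion | $A$ | Law of $W$ | Law of $W$ after tilting by $e^{\operatorname{tr}XA}$ |
|---|---|---|---|
| $\mathsf B_{36k}\to\mathsf P_k$ | $W-kI$ | $W_d(36k,I)$ | $W_d(36k,(I-X)^{-1})$ |
| $\mathsf P_{100k}\to\mathsf F_k$ | $100kI-W$ | $W_d(k,I)$ | $W_d(k,(I+X)^{-1})$ |

The law of $A$ is unitarily invariant. Expanding the exponential and using (A1) gives
$$
f/g=\sum_\lambda c_\lambda\,\mathbb E[s_\lambda(A)]\,s_\lambda,
\qquad c_\lambda=\frac{\dim S_\lambda}{|\lambda|!\,s_\lambda(1^d)}>0 .
$$
The series converges absolutely at $X$, since $|s_\lambda(A)|\le s_\lambda(|A|)$ and $\mathbb E\,e^{\operatorname{tr}X|A|}<\infty$ when $b<1$.

Let $h(X)=\mathbb E[e^{\operatorname{tr}XA};\,A\ge0]$. The same expansion shows that $h\ge0$. Write $|A|=A+2A_-$. By submultiplicativity,
$$
\frac{\|f-gh\|_X}{f(X)}
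\le\frac{g(X)}{f(X)}\,\mathbb E\big[e^{\operatorname{tr}X|A|};\,A_-\ne0\big]
\le\widetilde{\mathbb E}\big[e^{2b\operatorname{tr}A_-};\,A_-\ne0\big],\tag{1}
$$
where $\widetilde{\mathbb E}$ refers to the tilted law.

Let $w_i$ be the eigenvalues of $W$. The last integrand in (1) is at most $\prod_i(1+\psi(w_i))-1$, where
$$
\psi(w)=e^{2k}\,\mathbf 1\{w<k\}\qquad\text{or}\qquad\psi(w)=e^{w/8}\,\mathbf 1\{w>100k\}
$$
in the first and second case respectively. In the first case $\psi$ is decreasing and the tilted scale matrix is at least $I$. In the second, $\psi$ is increasing and the tilted scale matrix is at most $I$. By the min–max principle, replacing the scale matrix by $I$ can only increase the expectation. By (A4), the right side of (1) is therefore at most $\exp(\mathbb E\sum_i\psi(w_i))-1$.

In the first case (A4) gives $\Pr(w_{\min}<k)\le e^{-6k}$, so $\mathbb E\sum_i\psi(w_i)\le de^{-4k}$. In the second it gives $\Pr(w_{\max}>w)\le e^{-w/4}$ for $w\ge100k$, so $\mathbb E\sum_i\psi(w_i)\le2de^{-12k}$. Since $d\le k$, the quantity in (1) is at most $e^{-k}$ in both cases. Apply Lemma 7(a). ∎

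For part 4 we adjoin $k$ known eigenvalues that lie above those of $X$. This opens a gap in the Young diagram, across which the representation looks bosonic. The same phenomenon underlies the fixed-dimensional limit of Kahn and Guţă (2009). Here we need it uniformly in $d$.

***Proof of Conversions, part 4.*** Put
$$
p=\frac b{1+b},\qquad q=\frac y{1+y},\qquad\eta=\frac{q-p}4 .
$$
Let $K=Ck$, $L_0=K(p+\eta)$ and $L_1=K(q-\eta)$, so that $L_1-L_0=2\eta K$. Let $Y$ be a list of $k$ variables, all equal to $y$. Up to a constant factor, the partition function of $\mathsf F_K$ is
$$
f(X)=(1+y)^{kK}\det(I+X)^K=\sum_{\mu,\nu}s_{\nu'}(1^K)\,s_\mu(Y)\,s_{\nu/\mu}(X),\tag{2}
$$
by (A2). The target $\mathsf B_k(X/y)$ has partition function $g(X)=\det(I-X/y)^{-k}$.

Write $\nu^+$ for the first $k$ rows of $\nu$ and $\nu^-$ for the remaining rows. Call $\nu$ *separated* if $\nu_k\ge L_1$ and $\nu_{k+1}\le L_0$. Define
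$$
h(X)=\sum_{\nu\text{ separated}}s_{\nu'}(1^K)\,s_{\nu^+}(Y)\,s_{\nu^-}(X).
$$
Let $f_0$ be the part of (2) in which $\nu$ is separated and $\mu_k\ge L_0$. Clearly $0\le f_0\le f$. In these terms $\mu$ has at most $k$ rows and $\mu_k\ge\nu_{k+1}$. The top and bottom of $\nu/\mu$ then share no column, so
$$
s_{\nu/\mu}=s_{\nu^+/\mu}\,s_{\nu^-}.\tag{3}
$$

*Comparison of $f_0$ with $gh$.* The Cauchy identity gives
$$
s_{\nu^+}(Y)\,g(X)=\sum_\alpha s_\alpha(X)\,s_\alpha(Y^{-1})\,s_{\nu^+}(Y)
=\sum_{\alpha,\mu}c^{\nu^+}_{\mu\alpha}\,s_\alpha(X)\,s_\mu(Y).\tag{4}
$$
Here $\mu$ runs over all highest weights of $GL_k$, including those with negative entries, and $c^{\nu^+}_{\mu\alpha}$ is the multiplicity of $V_{\nu^+}$ in $V_\mu\otimes V_\alpha$. When $\mu$ is a partition, $\sum_\alpha c^{\nu^+}_{\mu\alpha}s_\alpha=s_{\nu^+/\mu}$. By (3), $f_0$ is exactly the part of $gh$ with $\mu_k\ge L_0$. In particular $f_0\le gh$.

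If $c^{\nu^+}_{\mu\alpha}\ne0$, then $\nu^+-\mu$ is a weight of $V_\alpha$, so $\mu_k\ge\nu_k-\alpha_1$. Thus $f_0$ contains every term of $gh$ with $\alpha_1\le2\eta K$. Give $\alpha$ the law proportional to $s_\alpha(X/y)s_\alpha(1^k)$. By (A3),
$$
1-\frac{f_0(X)}{g(X)h(X)}\le\Pr(\alpha_1>2\eta K)\le16^k(b/y)^{\eta K}.\tag{5}
$$

*Comparison of $f_0$ with $f$.* Normalize the terms of (2) to a probability law on $(\mu,\nu)$. Since $\nu_k\ge\mu_k$,
$$
1-\frac{f_0(X)}{f(X)}\le\Pr(\mu_k<L_1)+\Pr(\nu_{k+1}>L_0).
$$
By (A2), the law of $\mu$ is proportional to $s_\mu(Y)s_{\mu'}(1^K)$. Its complement $(K-\mu_k,\dots,K-\mu_1)$ has the law of the same form with $1/y$ in place of $y$. Hence (A3), with success probability $1-q$, bounds the first term.

For the second term, expand in the other order: $s_\nu(X,Y)=\sum_\lambda s_\lambda(X)s_{\nu/\lambda}(Y)$. This couples $\nu$ to a partition $\lambda$ whose law is proportional to $s_\lambda(X)s_{\lambda'}(1^K)$. The columns of $\nu/\lambda$ have length at most $k$, so $\nu_{k+1}\le\lambda_1$, and (A3) applies again. Therefore
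$$
1-\frac{f_0(X)}{f(X)}\le2\binom{K+k}{k}e^{-2\eta^2K}\le2\big(e(C+1)e^{-2\eta^2C}\big)^k.\tag{6}
$$
For large $C=C(b,y)$, both (5) and (6) are at most $e^{-k}$. Apply Lemma 7(b). ∎

***Proof of Comparison.*** We identify a scalar with that multiple of $I$. Every parameter below has its spectrum in a fixed compact subinterval of $(0,\infty)$, and of $(0,1)$ for the bosonic model. With $s=1/(16b)$, $y>b$ and $u>0$, Proposition 3 gives
$$
\mathsf P(X)\succeq\mathsf F(sX)\succeq\mathsf B(X/y)\succeq\mathsf G(y-X),\tag{7}
$$
$$
\mathsf P(X)\succeq\mathsf F(sX)\succeq\mathsf F(X^{-T}/s)\succeq\mathsf B(aX^{-T}/2)\succeq\mathsf P(X^{-T}),\tag{8}
$$
$$
\mathsf G(X)\succeq\mathsf G(X^T/u)\succeq\mathsf B\big(u(u+X^T)^{-1}\big)\succeq\mathsf P\big((u+X^T)^{-1}\big)\succeq\mathsf P(u+X).\tag{9}
$$
The last step of (9) uses (8). Alternating (7) and (9), we obtain
$$
\mathsf P(X)\succeq\mathsf G(2b-X)\succeq\mathsf P(3b-X)\succeq\mathsf G(X)
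$$
and
$$
\mathsf G(X)\succeq\mathsf P(b+X)\succeq\mathsf G(2b-X)\succeq\mathsf P(3b-X)\succeq\mathsf G(X-a/2)\succeq\mathsf P(X).
$$
Thus, on every spectral interval $[a,b]$,
$$
\mathsf P(X)\succeq\mathsf G(X)\succeq\mathsf P(X).\tag{10}
$$

By (8), (10) and part 1, the models $\mathsf P(X)$, $\mathsf P(X^{-T})$, $\mathsf G(X^{-T})$ and $\mathsf G(X^{-1})$ all convert into one another. Take $X=d\rho$. Then $\mathsf P_k(X)=\mathsf P_{kd}(\rho)$, and $\mathsf G_k(X^{-1})$ is equivalent to $W_d(k,\rho)$. Poissonization gives the theorem with error $C'e^{-k}$ for some $C'=C'(a,b)\ge1$. To remove the prefactor, use $\lceil1+\log C'\rceil k$ in place of $k$ and discard the surplus vectors or copies. ∎

***Proof of Risks and Blocks.*** For (a), compose a decision rule with $\mathcal M$ or $\mathcal R$. For (b), each block yields $j$ normal vectors to within $e^{-j}$. Pooling the blocks gives $Ck$ vectors to within $Cke^{-j}\le\varepsilon$. Apply $\mathcal R$ and then the given procedure. ∎

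***Proof of Transmission, upper bounds.*** We first need a rough estimate of $\rho$, which we obtain by purification as in Pelecanos et al. (2025b). Apply (A6) to each summand of $\mathsf P_t(\rho)$. The result is the coherent state with amplitude $\sqrt t\,\rho^{1/2}U$, averaged over a Haar unitary $U$. (The uniform phase of $U$ removes the terms between different summands.) The measurement in (A5) then returns
$$
Z=\sqrt t\,\rho^{1/2}U+\Gamma,
$$
where $\Gamma$ is a $d\times d$ standard complex normal matrix.

The unit vectors $Z/\|Z\|_F$ and $\rho^{1/2}U$ purify $\sigma=ZZ^*/\|Z\|_F^2$ and $\rho$. The sine of the angle between their complex lines is at most $\|\Gamma\|_F/\sqrt t$. Hence $\mathbb E\,\delta(\sigma^{\otimes m},\rho^{\otimes m})\le\sqrt{md^2/t}$, which recovers the known bound $N=O(md^2)$.

For the other bound, let $L\ge1$ be an integer and $t=C_1\kappa(m+d^2+dL)$, where $C_1\ge32$ is an absolute constant. Use $2\lceil4t\rceil$ copies to make two independent samples $\mathsf P_t(\rho)$. From the first, obtain $Z$ and put $S=ZZ^*/t$.

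By (A4), $\|\Gamma\|^2\le8(d+L)$ with probability at least $1-e^{-L}$. Since $\rho\ge I/(\kappa d)$, on this event $\|\rho^{-1/2}\Gamma\|\le\sqrt t/2$, and so
$$
\rho/4\le S\le9\rho/4 .
$$
We work on this event from now on; if a step cannot be carried out off the event, the output is arbitrary. The matrix $X=S^{-1/2}\rho S^{-1/2}$ has spectrum in $[4/9,4]$. The extreme eigenvalues $s_-\le s_+$ of $S$ satisfy $s_-\ge1/(4\kappa d)$ and $s_+/s_-\le9\kappa$.

Let $C_0$ be the absolute constant of the composite conversion (10) on $[4/9,4]$, and put $k=d+L+\lceil4(m+L)s_+\rceil$. Then
$$
k/s_-\le4\kappa d(d+L+1)+36\kappa(m+L),
$$
so $ts_-\ge C_0k$ if $C_1$ is large enough. Process the second sample as follows.

1. Filter with $\sqrt{s_-}\,S^{-1/2}$ to obtain $\mathsf P_{ts_-}(X)$, and reduce this to $\mathsf P_{C_0k}(X)$.
2. Apply (10), passing through classical normal vectors, to obtain $\mathsf P_k(X)$ to within $C_0e^{-k}$.
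3. Filter with $(S/s_+)^{1/2}$ to obtain $\mathsf P_{k/s_+}(\rho)$. Since $k/s_+\ge4(m+L)$, this gives $m$ copies to within $e^{-L}$.

Only $S$ and the normal vectors pass from sender to receiver. The total error is at most $(C_0+4)e^{-L}$. Take $L=\lceil\log((C_0+4)/\varepsilon)\rceil$. ∎

For the lower bounds we use random projections, which are also hard instances for tomography (Scharnhorst et al., 2025). Put $r=\lfloor d/2\rfloor\ge d/3$ and $\theta=(d-r)/d\ge1/2$. Let $P$ be a Haar-distributed projection of rank $r$, and let $Q=I-P$.

**Lemma 8.** *Let $\Phi$ map $n$ systems to $M$ systems. Suppose it is either a measure-and-prepare channel or a channel followed by transposition. If*
$$
\mathbb E\operatorname{tr}\big[(I-P^{\otimes M})\,\Phi((P/r)^{\otimes n})\big]\le6\theta/7,\tag{11}
$$
*then $n\ge Md^2/576$.*

*Proof.* In both cases $\operatorname{tr}[B\Phi(A)]=\operatorname{tr}[J(A\otimes B)]$ for some $J\ge0$ whose partial trace over the output is $I$. If $\Phi(A)=\sum_i\operatorname{tr}(\Lambda_iA)\sigma_i$, take $J=\sum_i\Lambda_i\otimes\sigma_i$. In the other case, take the full transpose of the channel's Choi matrix.

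By (A1), $\mathbb E P^{\otimes(n+M)}=\sum_\nu w_\nu\Pi_\nu$ with $w_\nu=s_\nu(1^r)/s_\nu(1^d)$. Let $\lambda$ have $n$ boxes. The projection $\Pi_\lambda\otimes I$ commutes with $\Pi_\nu$, and their product vanishes unless $\lambda\subseteq\nu$. Each box of $\nu/\lambda$ has content at most $\lambda_1+M-1$. The content formula in (A1) therefore gives
$$
\mathbb E P^{\otimes(n+M)}\le\sum_\lambda w_\lambda(1-u_\lambda)^M\,\Pi_\lambda\otimes I,
\qquad u_\lambda=\frac{d-r}{d+\lambda_1+M-1}.
$$
Take the trace against $r^{-n}J$. The weights $r^{-n}w_\lambda\operatorname{tr}\Pi_\lambda$ form the law of $\lambda$ under the state $(P/r)^{\otimes n}$. Also
$$
1-(1-u_\lambda)^M\ge\frac{Mu_\lambda}{1+(M-1)u_\lambda}\ge\frac{\theta}{1+\lambda_1/(Md)}.
$$
By Jensen's inequality, (11) forces $\mathbb E\lambda_1\ge Md/6$. On the other hand, $\mathbb E\lambda_1\le3n/d+2\sqrt n$ by (A1). One of these two summands is at least $Md/12$, and either case gives the claim. ∎

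***Proof of Transmission, lower bounds.*** Let $\Phi$ be a measure-and-prepare channel on $n$ copies with error at most $1/20$. In finite dimension we may assume that it has finitely many outcomes $i$, with output states $\sigma_i$. Consider
$$
\rho_P=\frac{\kappa P+Q}{\kappa r+d-r}.
$$
This state has condition number $\kappa$. It is a fixed mixture of $P/r$ and $I/d$, so a copy of $P/r$ can be turned into a copy of $\rho_P$.

*First bound.* We have $\operatorname{tr}Q\rho_P\le3\theta/(\kappa+2)$. Keep only $M=\min\{m,\lfloor(\kappa+2)/4\rfloor\}$ of the outputs. By a union bound, the left side of (11) for the composite channel is at most $3\theta/4+1/20\le6\theta/7$. Since $M\ge\min\{m,\kappa\}/6$, Lemma 8 gives
$$
n\ge c\,d^2\min\{m,\kappa\}.\tag{12}
$$

*Second bound.* We now show that, for a large absolute constant $C_2$,
$$
n\ge c\,m\min\{\kappa,d^2\}\qquad\text{when }m\ge C_2d^2.\tag{13}
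$$
This will finish the proof, since $\min\{md^2,\kappa(m+d^2)\}$ is at most $(C_2+1)d^2\min\{m,\kappa\}$ when $m<C_2d^2$, and at most $2m\min\{\kappa,d^2\}$ otherwise. The idea is that a description of a good output state determines $P$ accurately.

*Step 1: a test passed by $\rho_P^{\otimes m}$.* Measure the partition $\mu$ on $\rho_P^{\otimes m}$. Let $\mu^+$ be its first $r$ rows and $\mu^-$ the rest. The two eigenvalues of $\rho_P$ differ by at least $1/(2d)$. By (A1) and Chebyshev's inequality, for large $C_2$,
$$
\mu_r-\mu_{r+1}\ge\Delta:=\frac m{4d}\tag{14}
$$
with probability at least $0.99$.

Define a self-adjoint operator $H_P$ on $V_\mu$ by $\pi_\mu(P+xQ)=x^{|\mu^-|}x^{H_P}$ for $x>0$. Given $\mu$, the state on $V_\mu$ is proportional to $\kappa^{-H_P}$. Put $z(x)=\operatorname{tr}x^{H_P}$ and $z_0=s_{\mu^+}(1^r)s_{\mu^-}(1^{d-r})$. For $0<x<1$,
$$
z_0\le z(x)\le z_0(1-x)^{-r(d-r)}.\tag{15}
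$$
To see this, write $x^{|\mu^-|}z(x)=\sum_\beta s_\beta(1^r)\,s_{\mu/\beta}(xI_{d-r})$. The term $\beta=\mu^+$ gives the lower bound. Cutting a skew tableau below row $r$ shows that $s_{\mu/\beta}\le s_{\mu^+/\beta}\,s_{\mu^-}$ at positive arguments. The upper bound then follows from (4), with $k=r$ and $y=1$.

By (15),
$$
\mathbb E\big[(3/2)^{H_P}\mid\mu\big]=\frac{z(3/(2\kappa))}{z(1/\kappa)}\le\Big(1-\frac3{2\kappa}\Big)^{-d^2/4}\le e^{d^2/\kappa}.
$$
Hence $H_P\le\tau:=3d^2/\kappa+12$ with probability at least $0.99$. Let $T_P$ be the projection on which both (14) and $H_P\le\tau$ hold. Then $\operatorname{tr}T_P\rho_P^{\otimes m}\ge0.98$.

*Step 2: tests for distant projections are nearly orthogonal.* Let $P'$ also have rank $r$. Put $R=(I+P)/2$ and $R'=(I+P')/2$, and let $\gamma_1\ge\dots\ge\gamma_d$ be the singular values of $RR'$. With $\mu_{d+1}=0$,
$$
\|2^{-H_P}2^{-H_{P'}}\|=4^{|\mu^-|}\,\|\pi_\mu(RR')\|=4^{|\mu^-|}\prod_{j=1}^d(\gamma_1\cdots\gamma_j)^{\mu_j-\mu_{j+1}}.
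$$
For $j\ne r$, use $\gamma_1\cdots\gamma_j\le\|\wedge^jR\|\,\|\wedge^jR'\|=4^{-(j-r)_+}$. These factors cancel $4^{|\mu^-|}$, leaving the bound $(\gamma_1\cdots\gamma_r)^{\mu_r-\mu_{r+1}}$.

Split $\mathbb C^d$ into $r$ planes on which $P$ and $P'$ have rank one, together with a line in their common kernel if $d$ is odd. On that line the singular value of $RR'$ is $1/4$. On a plane with principal angle $\phi$, the two singular values satisfy
$$
\gamma_+\gamma_-=\tfrac14,\qquad\gamma_+^2+\gamma_-^2=\tfrac{17}{16}-\tfrac9{16}\sin^2\phi,\qquad\tfrac14\le\gamma_-\le\tfrac12\le\gamma_+.
$$
So the $r$ largest singular values are the $\gamma_+$, and $\gamma_+^2\le1-\frac9{16}\sin^2\phi$. Since $\|P-P'\|_F^2=2\sum\sin^2\phi$, we obtain
$$
\|T_PT_{P'}\|\le4^\tau\exp\big(-\Delta\|P-P'\|_F^2/8\big).
$$
If one state passes each of $T_P$ and $T_{P'}$ with probability at least $2/3$, then $4/3\le\|T_P+T_{P'}\|\le1+\|T_PT_{P'}\|$. In that case
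$$
\|P-P'\|_F^2\le16\tau/\Delta=64\,d\tau/m.\tag{16}
$$

*Step 3: an estimator.* For each outcome $i$, choose a rank $r$ projection $\widehat P_i$ with $\operatorname{tr}T_{\widehat P_i}\sigma_i\ge2/3$ if there is one, and choose it arbitrarily otherwise. On input $\rho_P^{\otimes n}$, the mean of $1-\operatorname{tr}T_P\sigma_i$ is at most $0.02+0.05$. By Markov's inequality, $\operatorname{tr}T_P\sigma_i\ge2/3$ with probability at least $0.79$. On this event (16) gives
$$
1-\frac{\operatorname{tr}P\widehat P_i}{r}=\frac{\|P-\widehat P_i\|_F^2}{2r}\le\frac{96\tau}m.
$$

Let $M=\lfloor m/(1000\tau)\rfloor$. As $\tau\le5d^2$, taking $C_2\ge5000$ ensures $M\ge m/(2000\tau)$ and $M\ge1$. Consider the channel that turns $(P/r)^{\otimes n}$ into $\rho_P^{\otimes n}$, performs the measurement of $\Phi$, and prepares $(\widehat P_i/r)^{\otimes M}$. For this channel the left side of (11) is at most $0.21+0.096<6\theta/7$. Lemma 8 gives $n\ge Md^2/576$. Since $\tau\le15\max\{d^2/\kappa,1\}$, this proves (13). ∎

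***Proof of Transposition.*** For the upper bound, transpose every state prepared in Theorem 4. This preserves trace distance. The proof of (12) applies to a channel followed by transposition, so $n\ge cd^2$. This also settles the lower bound for bounded $m$.

For large $m$, let $D$ be diagonal, with $r$ entries equal to $1$, $r$ entries equal to $-1$, and any remaining entry zero. Put $\rho_\pm=(I\pm C_3D/\sqrt m)/d$. These states have condition number at most $2$ once $m\ge9C_3^2$. For a large absolute constant $C_3$, Chebyshev's inequality gives $\delta(\rho_+^{\otimes m},\rho_-^{\otimes m})\ge0.9$. The inputs must therefore be at distance at least $0.8$. Their relative entropy is $O(n/m)$, so Pinsker's inequality gives $n\ge cm$. ∎

## A Standard Facts

**(A1) Schur–Weyl duality.** We have $(\mathbb C^d)^{\otimes N}=\bigoplus_{|\lambda|=N}V_\lambda\otimes S_\lambda$, where $S_\lambda$ is the Specht module. Let $\Pi_\lambda$ project onto the $\lambda$ summand. For a Haar unitary $U$, Schur's lemma and the hook-content formula give
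$$
\mathbb E(UAU^*)^{\otimes N}=\sum_\lambda\frac{s_\lambda(A)}{s_\lambda(1^d)}\Pi_\lambda,
\qquad
\frac{s_\lambda(1^r)}{s_\lambda(1^d)}=\prod_{(i,j)\in\lambda}\frac{r+j-i}{d+j-i}.
$$
The number $j-i$ is the content of the box $(i,j)$. If $\{\Pi_\lambda\}$ is measured on $N$ copies of a state with eigenvalues $p_1\ge\dots\ge p_d$, then
$$
\mathbb E\lambda_1\le Np_1+2\sqrt N,\qquad\mathbb E(\lambda_i-Np_i)^2\le CN
$$
with $C$ absolute (O'Donnell and Wright, 2017, Thms. 1.4 and 1.5).

**(A2) Cauchy identities** (Macdonald, 1995, §§I.4–I.5). We have $s_\nu(x,y)=\sum_\mu s_\mu(y)s_{\nu/\mu}(x)$, and
$$
\sum_\alpha s_\alpha(x)s_\alpha(y)=\prod_{i,j}(1-x_iy_j)^{-1},
\qquad
\sum_\nu s_{\nu/\mu}(x)s_{\nu'}(1^K)=s_{\mu'}(1^K)\prod_i(1+x_i)^K.
$$

**(A3) First rows.** Let $x=(x_1,\dots,x_\ell)$ with $\ell\le k$. We use the Robinson–Schensted–Knuth descriptions of the first row (Johansson, 2000; Gravner et al., 2001).

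Suppose the law of $\lambda$ is proportional to $s_\lambda(x)s_{\lambda'}(1^K)$. Then $\lambda_1$ is distributed as $\max_{i_1\le\dots\le i_K}\sum_j\xi_{i_jj}$, where the $\xi_{ij}$ are independent Bernoulli variables with means $x_i/(1+x_i)$. If these means are at most $p$, Hoeffding's inequality and a union bound give
$$
\Pr\big(\lambda_1>K(p+\eta)\big)\le\binom{K+k}{k}e^{-2\eta^2K}.
$$

Suppose the law of $\alpha$ is proportional to $s_\alpha(x)s_\alpha(1^k)$, with all $x_i\le v<1$. Then $\alpha_1$ is distributed as the largest sum along a monotone path through an $\ell\times k$ array of independent variables with $\Pr(\xi_{ij}=u)=(1-x_i)x_i^u$. There are at most $4^k$ paths, each has at most $2k$ entries, and $\mathbb E\,v^{-\xi_{ij}/2}\le2$. Hence $\Pr(\alpha_1>L)\le16^kv^{L/2}$.

**(A4) Wishart eigenvalues.** Let $w_1,\dots,w_d$ be the eigenvalues of $ZZ^*\sim W_d(K,I)$, with $K\ge d$. For $u\ge0$, each of the events
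$$
\sqrt{w_{\max}}>\sqrt K+\sqrt{2d}+u,\qquad\sqrt{w_{\min}}<\sqrt K-\sqrt{2d}-u
$$
has probability at most $e^{-u^2/2}$. This follows from the real case (Davidson and Szarek, 2001, Thm. II.13). Indeed, for a unit vector $v$, the real and imaginary parts of $\sqrt2Z^*v$ are images of unit vectors under one real standard normal $K\times2d$ matrix.

The $w_i$ form a determinantal process with a positive semi-definite kernel (Forrester, 2010, Ch. 5). Expanding the product and applying Hadamard's inequality to the correlation functions gives, for $\psi\ge0$,
$$
\mathbb E\prod_i(1+\psi(w_i))\le\exp\Big(\mathbb E\sum_i\psi(w_i)\Big).
$$

**(A5) Coherent states.** For $z\in\mathbb C^d$, put $|z\rangle=e^{-|z|^2/2}\bigoplus_jz^{\otimes j}/\sqrt{j!}$. The operators $\pi^{-d}|z\rangle\langle z|\,dz$ form a measurement, called heterodyne measurement. On $|v\rangle$ it returns $v$ plus a standard complex normal vector. On $\mathsf B_1(X)$ it returns $\mathsf G_1(I-X)$, because
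$$
\langle z|\mathsf B_1(X)|z\rangle=\det(I-X)\,e^{-z^*(I-X)z}.
$$
Conversely, if $z\sim\mathsf G_1(X)$, Wick's formula gives $\mathbb E|z\rangle\langle z|=\mathsf B_1((I+X)^{-1})$.

**(A6) Random purification** (Tang et al., 2025; see Pelecanos et al., 2025b, Thm. 1.1). Regard $\rho^{1/2}U$ as a unit vector $v_U\in\mathbb C^d\otimes\mathbb C^d$. For each $N$, one channel takes $\rho^{\otimes N}$ to $\mathbb E(v_Uv_U^*)^{\otimes N}$ for every $\rho$, where $U$ is a Haar unitary.
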